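\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\title{Oscillatory integrals related to Carleson's theorem:\\ fractional monomials and Bochner--Riesz means below $L\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\bz{\mathbf{z}}
\def\bm{\boldsymbol{\mu}}
\def\one{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $n\ge2$, the Bochner--Riesz means at the critical index converge almost everywhere for all functions in $L(\log L)^{1/2}(\log\log L)^{1/2}$. The same weak type bound holds for Guo's Carleson operators with fractional monomial phases. For integrable functions we lower the classical growth bound $o(\log R)$ to $(\log R)^{1/2+o(1)}$. The main step is a Vinogradov type estimate for oscillatory integrals against arbitrary equidistributed measures.
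\end{abstract}

\section{Introduction}

We study two kinds of maximal oscillatory integrals near $L^1$. The first kind was introduced by Guo \cite{Guo}. For $\epsilon\in\R$ and a Schwartz function $f$ on $\R$, let
\begin{align}
\mathcal C^{even}_\epsilon f(x)&:=\sup_{A\in\R}\Big|\int_\R e^{iA|y|^\epsilon}f(x-y)\frac{dy}{y}\Big|,\\
\mathcal C^{odd}_\epsilon f(x)&:=\sup_{A\in\R}\Big|\int_\R e^{iA\,\mathrm{sgn}(y)|y|^\epsilon}f(x-y)\frac{dy}{y}\Big|.
\end{align}
The second kind has the phase $R|y|$ in $\R^n$. It comes from the Bochner--Riesz means at the critical index,
\begin{equation}
B_Rf(x):=\frac1{(2\pi)^n}\int_{\R^n}\Big(1-\frac{|\xi|^2}{R^2}\Big)_+^{\frac{n-1}2}\hat f(\xi)e^{ix\cdot\xi}\,d\xi ,
\end{equation}
whose kernel behaves like $|y|^{-n}\cos(R|y|-n\pi/2)$ for $|y|\ge1/R$. We also write $B_R$ for the corresponding means of Fourier series on $\T^n$. For $n=1$ these are the partial sums in Carleson's theorem. Set
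\begin{equation}
\Phi(t):=t\,\big(\log(e+t)\,\log\log(e^e+t)\big)^{1/2}.
\end{equation}
Our main results are the following.

\begin{thm}\label{thmBR}
Let $n\ge2$, and let $X$ be $\R^n$ or $\T^n$. If $\int_X\Phi(|f|)<\infty$, then for all $\lambda>0$
\begin{equation}\label{eqBR}
\Big|\Big\{x\in X:\sup_{R>0}|B_Rf(x)|>\lambda\Big\}\Big|\le C_n\int_X\Phi(|f|/\lambda),
\end{equation}
and $B_Rf\to f$ almost everywhere as $R\to\infty$.
\end{thm}

\begin{thm}\label{thmG}
Let $\epsilon\in\R\setminus\{0,1,2,\dots\}$, and let $\mathcal C$ be $\mathcal C^{even}_\epsilon$ or $\mathcal C^{odd}_\epsilon$. Then for all Schwartz functions $f$ and all $\lambda>0$
\begin{equation}
|\{x\in\R:\mathcal Cf(x)>\lambda\}|\le C_\epsilon\int_\R\Phi(|f|/\lambda).
\end{equation}
\end{thm}

\begin{rem}
Theorem \ref{thmBR} is false with $t$ in place of $\Phi(t)$, by Stein's counterexample \cite{St61}. We do not determine the optimal function $\Phi$ in either theorem.
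\end{rem}

We recall what was known. Stein \cite{St58} proved almost everywhere convergence at the critical index for $f\in L(\log L)^2$, and Sunouchi \cite{Sun} for $f\in L\log L\log\log L$. For a fixed $R$, the operator $B_R$ is of weak type $(1,1)$ by a theorem of Christ \cite{Chr}. A Calder\'on--Zygmund argument with the usual $L^2$ decay gives \eqref{eqBR} with $t\log(e+t)$ in place of $\Phi(t)$. We know of no earlier convergence theorem for the full family $(B_R)_{R>0}$ in an Orlicz class larger than $L\log L$.

For comparison, in dimension one Antonov \cite{Ant} proved convergence of Fourier series in $L\log L\log\log\log L$, and the class $L\log L$ is reached in the recent preprint \cite{OAI}. Konyagin \cite{Kon} proved divergence in every class defined by a function $o(t(\log t/\log\log t)^{1/2})$. See \cite{Gab} for recent work on divergence.

Guo \cite{Guo} proved that the operators in Theorem \ref{thmG} are bounded on $L^p$ for $1<p<\infty$, building on the $TT^*$ method of Stein and Wainger \cite{SW}. The $L^p$ theory was developed further in \cite{GHLR} and \cite{Lie}. Endpoint estimates for the quadratic phase were studied by Fragkos, Krause and Lacey \cite{FKL}, who obtain lower bounds from Bohr sets. In the $L^p$ theory, a fractional exponent is a technical obstacle. Near $L^1$ it becomes an advantage: the Taylor series of the phase never terminates, and this prevents arithmetic resonances at long range.

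\subsection{Integrable functions}

For $f\in L^1(\T^n)$, the size of the kernel gives $B_Rf(x)=o(\log R)$ almost everywhere, the analogue of Hardy's theorem on partial sums. In dimensions $n\ge2$ the exponent of the logarithm can be halved.

\begin{thm}\label{thmL1}
Let $n\ge2$ and $f\in L^1(\T^n)$. For $N\ge16$ and $\lambda>0$,
\begin{equation}\label{eqL1}
\Big|\Big\{\sup_{R\le N}|B_Rf|>\lambda\Big\}\Big|\le C_n(\log N\log\log N)^{1/2}\frac{\|f\|_1}\lambda .
\end{equation}
Moreover, $B_Rf(x)=o\big((\log R)^{1/2}(\log\log R)^2\big)$ for almost every $x$.
\end{thm}

\subsection{Connection with Vinogradov's method}

All three theorems follow from one estimate at a single scale. Call $\epsilon\in\R$ \emph{admissible} if $\epsilon\notin\{0,1,2,\dots\}$ when $n=1$, and if $\epsilon\notin\{0,2,4,\dots\}$ when $n\ge2$. Fix a smooth function $a$ supported in $\{1/2\le|y|\le2\}$, and put
\begin{equation}
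T_lf(x):=\sup_{2^l\le|R|<2^{l+1}}\Big|\int_{\R^n}e^{iR|y|^\epsilon}a(y)f(x-y)\,dy\Big|.
\end{equation}

\begin{thm}\label{thmS}
Let $\epsilon$ be admissible. There are constants $C_0,c_0>0$ with the following property. Let $l\ge2$ and $h$ be integers with $C_0\sqrt{l\log l}\le h\le l$. Suppose that
\begin{equation}\label{dens}
\int_Q|f|\le|Q|\quad\text{for every dyadic cube $Q$ of side $2^{-h}$.}
\end{equation}
Then for every unit cube $Q_0$,
\begin{equation}\label{eqS}
\int_{Q_0}T_lf\lesssim e^{-c_0h^2/l}.
\end{equation}
\end{thm}

The hypothesis says nothing about $f$ below the scale $2^{-h}$, which may be far larger than the wavelength $2^{-l}$. Thus $f$ may approximate a sum of $2^{nh}$ point masses, and \eqref{eqS} is then a bound for a very short exponential sum. The theorem fails for $n=\epsilon=1$: place the masses on $2^{-h}\Z$ and take $R\in2\pi2^h\Z$.

The proof follows the pattern of Vinogradov's method for the zeta function (see \cite[Section 8.5]{IK}). We apply H\"older's inequality in both variables, and use a mean value theorem with many variables. Two new points arise. The masses have no translation structure, so the variable $x$ has to supply the bilinear form. Also, $R$ is an arbitrary function of $x$. We deal with this on very short intervals, by decoupling in a \emph{fixed} degree, and then join the intervals by interpolation.

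\medskip
{\bf Organisation of Paper:} Section \ref{sec2} derives Theorems \ref{thmBR} and \ref{thmG} from Theorem \ref{thmS}. Section \ref{sec3} proves Theorem \ref{thmS}. Section \ref{sec4} proves Theorem \ref{thmL1}.

\medskip
{\bf Notations:} The constants $C,c$, and those implicit in $\lesssim$, may depend on $n$, $\epsilon$ and $a$. We denote the Hardy--Littlewood maximal operator by $M$ and the maximal Hilbert transform by $H^*$.

\section{Proof of Theorems \ref{thmBR} and \ref{thmG}}\label{sec2}

\subsection{Strategy of the proof}

Let $a_k(y)=2^{-kn}a(2^{-k}y)$ and $T_{A,k}f=(e^{iA|\cdot|^\epsilon}a_k)*f$. The \emph{level} of the pair $(A,k)$ is $l(A,k)=\lfloor\log_2(|A|2^{k\epsilon})\rfloor$. For a fixed $A$, each level is taken by $O(1)$ values of $k$. Define
\begin{equation}
\cO f:=\sup_{A\ne0}\sum_{k:\ l(A,k)\ge0}|T_{A,k}f|,\qquad
\cO_Lf:=\sup_{A\ne0}\sum_{k:\ 0\le l(A,k)\le L}|T_{A,k}f|.
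\end{equation}

\begin{prop}\label{propO}
Let $\epsilon$ be admissible and $L\ge2$. Then
\begin{equation}\label{eqO}
|\{\cO f>1\}|\lesssim\int\Phi(|f|),\qquad |\{\cO_Lf>1\}|\lesssim\sqrt{L\log L}\,\|f\|_1 .
\end{equation}
Both estimates also hold for periodic $f$, with measures and integrals taken on $\T^n$.
\end{prop}

We first deduce the two theorems. Choose a smooth radial $\psi$, supported in $\{1/2\le|y|\le2\}$, with $\sum_k\psi(2^{-k}y)=1$ for $y\neq0$.

\medskip\noindent{\bf Proof of Theorem \ref{thmG}:} Insert this partition of unity. In the terms with $|A|2^{k\epsilon}<1$, replace the exponential by $1$. The errors form a geometric series, so these terms contribute at most $C(Mf+H^*f)$. The other terms are bounded by two operators $\cO$, with $a(y)=\psi(y)y^{-1}\one_{\pm y>0}$. Now apply Proposition \ref{propO} to a multiple of $f$. \hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{thmBR}:} Take $\epsilon=1$ and $a(y)=\psi(y)|y|^{-n}$. The kernel of $B_1$ is a multiple of $|y|^{1/2-n}J_{n-1/2}(|y|)$. By the asymptotics of the Bessel function,
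\begin{equation}\label{decB}
B_Rf=E_R*f+\sum_{k:\ R2^k\ge1}\big(c_+T_{R,k}f+c_-T_{-R,k}f\big),
\end{equation}
where $|E_R(y)|\lesssim R^n(1+R|y|)^{-n-1}$. Hence $\sup_R|B_Rf|\lesssim Mf+\cO f$ on $\R^n$.

On $\T^n$ we may assume $R\ge1$, since $B_Rf$ is the mean of $f$ for $R<1$. Let $k\ge0$ and $l=l(R,k)$. The multiplier of $T_{\pm R,k}$ is $O(2^{-cl})$ by Lemma \ref{lemL2}(a) below. For $|\xi|\ge2R$ it is $O((2^k|\xi|)^{-n-1})$, by integration by parts. Summing over $\xi\in\Z^n$ gives
\begin{equation}\label{tail}
\|T_{\pm R,k}f\|_\infty\lesssim R^n2^{-cl}\|f\|_{L^1(\T^n)}.
\end{equation}
So the series in \eqref{decB} converges in $L^1(\T^n)$ for periodic $f$. The multipliers of its partial sums converge pointwise to that of $B_R$, because the latter is continuous. Thus \eqref{decB} holds on $\T^n$ as well.

In both cases \eqref{eqBR} follows from Proposition \ref{propO}. Since $\Phi(2t)\lesssim\Phi(t)$, test functions are dense in the Orlicz space, and convergence follows in the usual way. \hfill$\Box$

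\subsection{Two $L^2$ estimates}

Let $T_{l,k}f=\sup\{|T_{A,k}f|:l(A,k)=l\}$. This is a dilate of $T_l=T_{l,0}$. Enlarging $C_0$, we may assume $c_0C_0^2\ge8$. Put
\[
H(l):=C_0\sqrt{(l+2)\log(l+2)}.
\]

\begin{lem}\label{lemL2}
Let $l\ge0$.

\emph{(a)} There is $c\in(0,1]$ with $\|\sup_kT_{l,k}f\|_2\lesssim2^{-cl}\|f\|_2$.

\emph{(b)} Let $h>H(l)$ be an integer. Let $b=\sum_Qb_Q$, where the $Q$ are distinct dyadic cubes of side $2^{k-h}$, and each $b_Q$ is supported in $Q$ with $\int b_Q=0$ and $\|b_Q\|_1\lesssim|Q|$. Then $\|T_{l,k}b\|_2^2\lesssim\eta_{l,h}\|b\|_1$. Here $\eta_{l,h}=(l+2)^{-8}$ if $h\le2l$, and $\eta_{l,h}=2^{l-h}$ if $h>2l$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lemL2}:} On a unit cube $Q_0$, the function $T_lf$ is bounded by the integral of $C|f|$ over a bounded neighbourhood of $Q_0$. Multiply this bound by \eqref{eqS} and sum over $Q_0$. Under the hypotheses of Theorem \ref{thmS} we get
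\begin{equation}\label{L2L1}
\|T_lf\|_2^2\lesssim e^{-c_0h^2/l}\|f\|_1 .
\end{equation}

(a) We may assume that $l$ is large, as $T_{l,k}f\lesssim Mf$. With $h=l$, \eqref{L2L1} gives $\|T_lf\|_2^2\lesssim e^{-c_0l}\|f\|_\infty\|f\|_1$. Let $f$ be supported in a unit cube, with $\|f\|_2=1$, and split it at height $e^{c_0l/3}$. Use the last bound for the small part and $\|T_lg\|_2\lesssim\|g\|_1$ for the large part. This gives $\|T_lf\|_2\lesssim e^{-c_0l/3}$. Since $T_l$ is local, $\|T_l\|_{2\to2}\lesssim e^{-c_0l/3}$.

Let $P_j$ be a smooth Fourier multiplier equal to $1$ for $C^{-1}2^j\le|\xi|\le C2^j$ and supported in the doubled annulus. As $|\nabla|y|^\epsilon|\sim1$ on the support of $a$, integration by parts gives
\[
T_{l,k}f\le T_{l,k}P_{l-k}f+C2^{-l}Mf.
\]
Bound the supremum of the first terms by their $\ell^2$ sum in $k$, and use Plancherel's theorem.

(b) Rescale to $k=0$. If $h>2l$, the cancellation of the $b_Q$ gives $T_lb\lesssim2^{l-h}$, and also $\|T_lb\|_1\lesssim\|b\|_1$. If $h\le2l$ and $l$ is large, apply \eqref{L2L1} with $\lceil H(l)\rceil$ in place of $h$. For bounded $l$ it suffices to note that $T_lb\lesssim1$. \hfill$\Box$

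\subsection{Proof of Proposition \ref{propO}}

We estimate part of the bad function in $L^2$, as in \cite{Fef} and \cite{Chr}, and split the rest according to its size, as in \cite{STW}.

Apply the Calder\'on--Zygmund decomposition to $\Phi(|f|)$ at height $1$. It gives disjoint dyadic cubes $Q$ with $\sum|Q|\le\int\Phi(|f|)$. The averages of $|f|$ on these cubes are $O(1)$, and $|f|\le1$ almost everywhere outside them. Write $f=g+b$, where $b$ equals $f$ minus its average on each $Q$, and vanishes elsewhere. Then
\[
\|g\|_2^2\lesssim\|f\|_1,\qquad\int\Phi(|b|)\lesssim\int\Phi(|f|).
\]
By Lemma \ref{lemL2}(a), $\|\cO g\|_2^2\lesssim\|f\|_1$.

Let $b_s$ be the restriction of $b$ to the cubes of side $2^s$. Outside $\bigcup3Q$ we have $T_{A,k}b=\sum_{h\ge0}T_{A,k}b_{k-h}$. Let $l=l(A,k)$, and let $c$ be as in Lemma \ref{lemL2}(a). We separate the terms with $h>H(l)$, and split the others according to whether $|b|\le2^{cl}$. Outside $\bigcup3Q$ this gives $\cO b\lesssim U_1+U_2+U_3$, where
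\begin{align*}
U_1&=\sum_{l\ge0}\sum_{h>H(l)}\sup_kT_{l,k}b_{k-h},\\
U_2&=\sum_{l\ge0}\sum_{0\le h\le H(l)}\sup_kT_{l,k}\big(b_{k-h}\one_{|b|\le2^{cl}}\big),\\
U_3&=\sum_k\sum_{h\ge0}|a_k|*\Big(|b_{k-h}|\,\one_{\{|b|>1,\ h\le H(c^{-1}\log_2|b|)\}}\Big).
\end{align*}
For $U_3$ we used that $h\le H(l)$ and $|b|>2^{cl}$ imply $h\le H(c^{-1}\log_2|b|)$. Bounding the suprema by $\ell^2$ sums and using Lemma \ref{lemL2}, we obtain
\[
\|U_1\|_2+\|U_2\|_2\lesssim\Big(\sum_l\sum_{h>H(l)}\eta_{l,h}^{1/2}+\sum_lH(l)2^{-cl/2}\Big)\|b\|_1^{1/2}\lesssim\|f\|_1^{1/2}.
\]
Moreover,
\[
\|U_3\|_1\lesssim\int_{|b|>1}|b|\,H(c^{-1}\log_2|b|)\lesssim\int\Phi(|f|).
\]
Chebyshev's inequality now gives the first estimate in \eqref{eqO}.

For the second estimate, decompose $|f|$ in place of $\Phi(|f|)$. Keep $U_1$, and bound the remaining terms by $\sum_k\sum_{0\le h\le H(L)}|a_k|*|b_{k-h}|$. This function has $L^1$ norm $O(H(L)\|f\|_1)$.

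Finally, let $f$ be periodic. Restrict the sums to $k\le k_0$ and apply \eqref{eqO} to $f\one_{[-N,N]^n}$. Divide by $N^n$, let $N\to\infty$, and then let $k_0\to\infty$. \hfill$\Box$

\section{Proof of Theorem \ref{thmS}}\label{sec3}

\subsection{Parameters, and reduction to a line}

Put $q=10^6$ and $d=4q$. Given $l$ and $h$, define
\[
\Lambda=2^l,\qquad u=\lceil ql/h\rceil,\qquad v=\Big\lfloor\frac l{200u^2}\Big\rfloor,\qquad\sigma=2^{-v}.
\]
If $C_0$ is large, then $l$ is large, $q\le u\le l$, and
\[
v\ge\frac{h^2}{1600q^2l}\ge\frac{C_0^2\log l}{1600q^2}.
\]
It therefore suffices to prove \eqref{eqS} with the bound $\sigma^c$. We have
\begin{equation}\label{Lsig}
\sigma^{-200u^2}\le\Lambda\le\sigma^{-400u^2}.
\end{equation}
Constants in this section do not depend on $C_0$, $l$ or $h$. Taking $C_0$ large, we can make $\sigma$ smaller than any given power of $1/u$. In particular, we may assume that
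\begin{equation}\label{absorb}
(Cu)^{Cu}\le\sigma^{-u}
\end{equation}
for each of the finitely many constants $C$ that occur. We also set
\[
r_1=\sigma^{10u},\qquad r_0=\sigma^{30u},\qquad K=3u^2,\qquad\gamma=\sigma^{70u^2}.
\]
Note that $r_0\ge2^{-h}$.

Let $\beta=\min(n,2)$. A \emph{square} is a dyadic square in $\C$ if $\beta=2$, and a dyadic interval in $\R\subset\C$ if $\beta=1$. Its side is denoted by $\ell(S)$. For $t\in\R$ and $z\in\C$ write
\[
\varphi_z(t)=|t-z|^\epsilon .
\]

\begin{prop}\label{propline}
Let $I$ be an interval of length $1/50$, and let $S_0$ be a square of side $r_1$. Assume that $1/4\le|t-z|\le4$ for $t\in I$ and $z\in S_0$. If $\beta=2$, assume also that $\operatorname{Im}z\ge1/4$ on $S_0$. Let $\nu$ be a complex measure on $S_0$ with $|\nu|(S)\le\ell(S)^\beta$ for all squares $S$ with $\ell(S)\ge r_0$. Then
\begin{equation}\label{eqline}
\eta:=\frac1{|I|}\int_I\sup_{\Lambda\le R\le2\Lambda}\Big|r_1^{-\beta}\int e^{iR\varphi_z(t)}\,d\nu(z)\Big|\,dt\lesssim\sigma^c .
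\end{equation}
\end{prop}

Let us see why this implies Theorem \ref{thmS}. Negative $R$ are handled by conjugation. By \eqref{dens}, the integral of $|f|$ over any set is at most a constant times the measure of its $r_0$-neighbourhood. This property is invariant under rotations. So we may assume that $a$ is supported in a ball of radius $1/100$ centred on the last coordinate axis.

Split the integral $\int e^{iR|x-y|^\epsilon}a(x-y)f(y)\,dy$ into cubes $Q$ of side $r_1$, with centres $y_Q$. For $x\in Q_0$ only $O(r_1^{-n})$ cubes matter. Replacing $a(x-y)$ by $a(x-y_Q)$ causes a total error $O(r_1)$. It remains to show that each $Q$ contributes $O(r_1^n\sigma^c)$ to the integral over those $x$ for which $a(x-y_Q)\ne0$.

For $n=1$ this is \eqref{eqline}. For $n\ge2$ write $x=(t,x')$ and $y=(y_1,y')$, and fix $x'$. Then
\[
|x-y|=|t-z|,\qquad z=y_1+i|y'-x'|.
\]
Push the measure $f\one_Q\,dy$ forward under the map $y\mapsto z$. The image is carried by $O(1)$ squares of side $r_1$, positioned as in Proposition \ref{propline}. Its total variation on a square of side $\ell\ge r_0$ is $O(\ell^2r_1^{n-2})$. Apply \eqref{eqline} and integrate in $x'$.

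\subsection{Three lemmas}

We keep the setting of Proposition \ref{propline}. The first lemma is the only place where we use the admissibility of $\epsilon$, beyond $\epsilon\ne0$.

\begin{lem}\label{lemexp}
Fix $z_0\in S_0$. There are functions $c_j$ on $S_0$, for $j\in\Z$, and numbers $\gamma_j$ with $C^{-j}\le|\gamma_j|\le C^j$, for $j\ge1$, such that the following holds.

\emph{(a)} We have $|c_j(z)|\lesssim(C|z-z_0|)^{|j|}$. For $j\ge1$,
\[
c_j(z)=\gamma_j(z-z_0)^j+O\big((C|z-z_0|)^{j+1}\big).
\]

\emph{(b)} Let $\Psi=\sum\pm\varphi_z$ be a sum of at most $4K$ terms, with $z\in S_0$ and $|z-z_0|\le r\le2r_1$. Let $C_j=\sum\pm c_j(z)$ be the corresponding sum. Let $1\le m\le50u$, and let $t_0,\dots,t_{2m}\in I$ satisfy $\prod_{i'\ne i}|t_i-t_{i'}|\ge\Delta$ for each $i$. Then
\[
\max_{|j|\le m}|C_j|+\sup_I|\Psi|\le\sigma^{-u}\Delta^{-1}\Big(\max_i|\Psi(t_i)|+r^{m+1}\Big).
\]
\end{lem}

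The second lemma says that an arbitrary function $R(t)$ can resonate with only few polynomials. The trivial count would have an exponent of size about $d+1$.

\begin{lem}\label{lemcover}
There is $\kappa\in(0,1/(2d)]$ such that the following holds for all large $\Lambda$ and all measurable $R:[0,1]\to[\Lambda,2\Lambda]$. Consider the real polynomials $P$ of degree at most $d$, with coefficients at most $\Lambda^\kappa$ in absolute value, for which
\[
\Big|\int_0^1e^{iR(t)P(t)}\,dt\Big|\ge\tfrac12\Lambda^{-\kappa}.
\]
They can be covered by $\Lambda^2$ balls of radius $1/\Lambda$ in the supremum norm on $[0,1]$.
\end{lem}

The third lemma is our mean value theorem. Let $\Gamma$ consist of $6u+1$ equally spaced points of $I$, including its endpoints, and put $\|\Psi\|^2=\sum_{t\in\Gamma}|\Psi(t)|^2$. Let $\mu=r_1^{-\beta}|\nu|$, a positive measure of mass at most $1$. On $S_0^{2K}$ we use the measure $\bm=\mu^{\otimes2K}$. For $\bz=(z_1,\dots,z_K,z_1',\dots,z_K')$ put
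\[
\Psi_\bz=\sum_{j=1}^K(\varphi_{z_j}-\varphi_{z'_j}).
\]

\begin{lem}\label{lemmean}
For every real function $\Psi_0$ on $I$,
\[
\bm\{\bz:\|\Psi_\bz-\Psi_0\|\le\gamma\}\lesssim\sigma^{u^3}.
\]
\end{lem}

We first show how the three lemmas combine, and prove them afterwards.

\subsection{Proof of Proposition \ref{propline}}

Partition $I$ into equal intervals $J$, of length between $\Lambda^{-1/d}/2$ and $\Lambda^{-1/d}$. By \eqref{Lsig}, $|J|\le\sigma$. Let $s=2\lceil(100u+1)/q\rceil$, so that
\[
200u/q\le s\le204u/q .
\]
We may assume $\eta\ge\sigma^{1/2}$. Choose measurable functions $R:I\to[\Lambda,2\Lambda]$ and $\alpha$, with $|\alpha|=1$, that linearise \eqref{eqline} up to a factor $2$. For a real function $\Psi$ put
\[
G^\alpha_J(\Psi)=\frac1{|J|}\int_J\alpha(t)e^{iR(t)\Psi(t)}\,dt,\qquad G_J(\Psi)=\frac1{|J|}\int_Je^{iR(t)\Psi(t)}\,dt .
\]
The $\mu$-integral of the average over $J$ of $|G_J^\alpha(\varphi_z)|$ is then at least $\eta/2$.

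\subsubsection{The lower bound}

There is a set of $z$, of $\mu$-measure at least $\eta/4$, on which this average is at least $\eta/4$. For each such $z$, a proportion at least $\eta/8$ of the intervals satisfy $|G^\alpha_J(\varphi_z)|\ge\eta/8$.

Choose $J_1,\dots,J_s$ independently and uniformly at random. The intervals within distance $\sigma$ of a given one form a proportion $O(\sigma)$, and $Cs\sigma\le\eta/16$. So with probability at least $(\eta/16)^s$, the chosen intervals are $\sigma$-separated and all satisfy the last inequality. By Fubini's theorem we can fix $\sigma$-separated intervals $J_1,\dots,J_s$ with
\begin{equation}\label{low1}
\int\prod_{i=1}^s|G^\alpha_{J_i}(\varphi_z)|^2\,d\mu(z)\ge(\eta/16)^{3s+1}\ge(\eta/16)^u .
\end{equation}

For $\omega=(t_i,t_i')_{i\le s}\in\prod_i(J_i\times J_i)$, write
\[
\omega(\Psi)=\sum_i\big(R(t_i)\Psi(t_i)-R(t'_i)\Psi(t'_i)\big).
\]
Expanding the product shows that the left side of \eqref{low1} is at most the average over $\omega$ of $|\int e^{i\omega(\varphi_z)}d\mu(z)|$. Apply H\"older's inequality with exponent $2K=6u^2$, expand the power, and average over $\omega$ first. Since $\omega$ is linear in $\Psi$, we get
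\begin{equation}\label{low2}
(\eta/16)^{6u^3}\le\int\prod_{i=1}^s|G_{J_i}(\Psi_\bz)|^2\,d\bm(\bz).
\end{equation}

\subsubsection{The upper bound}

Let $\mathcal E$ be the set of $\bz$ such that $|G_{J_i}(\Psi_\bz)|\ge\Lambda^{-\kappa}$ for at least $s/2$ indices $i$. Outside $\mathcal E$, the integrand in \eqref{low2} is at most $\Lambda^{-\kappa s}\le\sigma^{\kappa u^3/25}$. We claim that
\begin{equation}\label{Esmall}
\bm(\mathcal E)\lesssim\sigma^{u^3/2}.
\end{equation}
Together with \eqref{low2}, this gives $\eta\lesssim\sigma^{\kappa/150}$, as required.

Rescale $J_i$ to $[0,1]$. There $\Psi_\bz$ differs from its Taylor polynomial of degree $d$ by $O(K\Lambda^{-1-1/d})$, and this polynomial has coefficients $O(K)$. Since $K\le l$ and $l$ is large, Lemma \ref{lemcover} applies to the polynomial whenever $|G_{J_i}(\Psi_\bz)|\ge\Lambda^{-\kappa}$.

To each $\bz\in\mathcal E$ assign $s/2$ such indices, and for each of them one of the $\Lambda^2$ balls that contains the Taylor polynomial. This divides $\mathcal E$ into at most
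\begin{equation}\label{classes}
2^s\Lambda^s\le\sigma^{-401u^2\cdot204u/q}\le\sigma^{-u^3/2}
\end{equation}
classes.

Let $\bz$ and $\bz'$ lie in the same class, and put $\Psi=\Psi_\bz-\Psi_{\bz'}$. Then $|\Psi|\le3/\Lambda$ on $s/2$ of the intervals. Take $q$ equally spaced points in each of these intervals, and keep $100u+1$ of the points. Distances within one interval are at least $\Lambda^{-1/d}/(2q)$, and all other distances are at least $\sigma$. So Lemma \ref{lemexp}(b) applies with $z_0$ the centre of $S_0$, and with
\[
m=50u,\qquad r=r_1,\qquad\Delta=\sigma^{101u}\Lambda^{-1/4}.
\]
By \eqref{Lsig}, $r_1^{m+1}\le\sigma^{500u^2}\le1/\Lambda$. Hence
\[
\sup_I|\Psi|\le4\sigma^{-102u}\Lambda^{-3/4}\le\sigma^{71u^2},
\]
and so $\|\Psi\|\le\gamma$. By Lemma \ref{lemmean}, each class is contained in a set of measure $O(\sigma^{u^3})$. With \eqref{classes}, this proves \eqref{Esmall}. \hfill$\Box$

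\subsection{Proof of Lemma \ref{lemexp}}

Let $w=z-z_0$ and $\tau=1/(t-z_0)$. We construct an expansion
\begin{equation}\label{expand}
\varphi_z(t)=|t-z_0|^\epsilon\sum_{j\in\Z}c_j(z)\zeta(t)^j,
\end{equation}
where $|\zeta|\sim1$ and $|\zeta(t)-\zeta(t')|\sim|t-t'|$ on $I$.

If $\beta=1$, then $\varphi_z=|t-z_0|^\epsilon(1-w\tau)^\epsilon$. Take $\zeta=\tau$ and $\gamma_j=(-1)^j\binom\epsilon j$, with $c_j=0$ for $j<0$.

If $\beta=2$, then
\[
\varphi_z=|t-z_0|^\epsilon(1-w\tau)^{\epsilon/2}(1-\bar w\bar\tau)^{\epsilon/2}.
\]
Put $b=\operatorname{Im}z_0$ and $\zeta=(t-\bar z_0)/(t-z_0)$. Then $|\zeta|=1$, and
\[
\tau=\frac{\zeta-1}{2ib},\qquad\bar\tau=-\frac{\zeta^{-1}-1}{2ib}.
\]
Expand both binomials. The term containing $w^p\bar w^{p'}$ is a combination of the powers $\zeta^j$ with $-p'\le j\le p$. The sum of the absolute values of its coefficients is at most $(C|w|)^{p+p'}$. For $j\ge1$, the only term of total degree at most $j$ that contributes to $\zeta^j$ has $(p,p')=(j,0)$. This gives \eqref{expand} and (a), with
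\[
\gamma_j=\binom{\epsilon/2}j(-2ib)^{-j}.
\]
In both cases, admissibility says that no binomial coefficient vanishes. Ratios of consecutive coefficients tend to $1$ in absolute value, so $C^{-j}\le|\gamma_j|\le C^j$.

For (b), the terms with $|j|>m$ in \eqref{expand} contribute $O(K(Cr)^{m+1})$ to $\Psi$. Apply Lagrange's interpolation formula, with nodes $\zeta(t_i)$, to the polynomial $\sum_{|j|\le m}C_j\zeta^{j+m}$. It gives
\[
|C_j|\le C^m\Delta^{-1}\Big(\max_i|\Psi(t_i)|+K(Cr)^{m+1}\Big),\qquad|j|\le m .
\]
Insert this in \eqref{expand} to bound $\sup_I|\Psi|$, noting that $\Delta\le1$, and use \eqref{absorb}. \hfill$\Box$

\subsection{Proof of Lemma \ref{lemcover}}

We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form (see also \cite{Dem}). Let $D\ge1$ and $p=D(D+1)$, and partition $[0,1]$ into intervals $J$ of length $\rho$. Suppose that $F_J\in L^p(\R^D)$ has Fourier support within $O(\rho^D)$ of the arc $\{(t,\dots,t^D):t\in J\}$. Then for every $\delta>0$,
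\begin{equation}\label{dec}
\Big\|\sum_JF_J\Big\|_p\lesssim_{D,\delta}\rho^{-\delta}\Big(\sum_J\|F_J\|_p^2\Big)^{1/2}.
\end{equation}
The passage from the curve to a cone is the iteration of Pramanik and Seeger \cite{PS}. Closely related estimates underlie the restricted projection theorem of Gan, Guo and Wang \cite{GGW}.

For $\mathbf c\in\R^{d+1}$ and $|\alpha|\le1$, put
\[
G(\mathbf c)=\int_0^1\alpha(t)e^{iR(t)(c_0+c_1t+\dots+c_dt^d)}\,dt .
\]
With $p_0=d(d+1)$, we claim that
\begin{equation}\label{moment}
\int_{[-1,1]^{d+1}}|G|^{p_0}\lesssim\Lambda^{-d+1/5}.
\end{equation}

Fix a multiple $N$ of $d!$ with $N\ge10dp_0$. Choose $\rho$, a power of $2$, with $\rho^{-N}\sim\Lambda$. Split $[\Lambda,2\Lambda]$ into $\rho^{-d}$ equal intervals, and split $\alpha$ accordingly. At the cost of a factor $\rho^{-dp_0}\lesssim\Lambda^{1/10}$ in \eqref{moment}, we may assume that $R(t)/R_0=1+O(\rho^d)$ on the support of $\alpha$, for some $R_0\in[\Lambda,2\Lambda]$.

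Let $\chi$ be a Schwartz function with $|\chi|\ge1$ on $[-1,1]^{d+1}$ and with Fourier support in the unit ball. Let $F_J$ be $\chi$ times the part of $G$ coming from $t\in J$. Then $|F_J|\le|J||\chi|$. The Fourier support of $F_J$ lies within distance $1$ of the points $R(t)(1,t,\dots,t^d)$ with $t\in J$ and $\alpha(t)\ne0$.

For $0\le i<N$ put $D_i=\min(d,\lfloor N/(i+1)\rfloor)$ and $p_i=D_i(D_i+1)$, and put $p_N=2$. Define
\[
X_i=\max_{|J|=\rho^i}\int\big(|F_J|/|J|\big)^{p_i},
\]
the maximum being over dyadic intervals. Fix $J=[t_0,t_0+\rho^i]$ and $D=D_i$. There is a linear surjection $\R^{d+1}\to\R^D$, of norm $O(\Lambda^{-1}\rho^{-iD})$, which sends
\[
R_0(1,t,\dots,t^d)\mapsto\big(\rho^{-ij}(t-t_0)^j\big)_{j=1}^D .
\]
Its norm is $O(\rho^D)$, because $(i+1)D\le N$. So it maps the Fourier support of each $F_{J'}$, with $J'\subset J$ of length $\rho^{i+1}$, to within $O(\rho^D)$ of the corresponding arc. We may therefore apply \eqref{dec}, after a linear change of variables and Fubini's theorem. Since $|F_{J'}|/|J'|\lesssim1$ and $p_{i+1}\le p_i$, we obtain
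\[
X_i\lesssim\rho^{p_i/2-1/10}X_{i+1}.
\]
Also $X_N\lesssim1$, and
\[
\sum_{i<N}\frac{p_i}2=\sum_{D=1}^dD\cdot\#\{i:D_i\ge D\}=\sum_{D=1}^dD\cdot\frac ND=dN .
\]
Hence $X_0\lesssim\Lambda^{-d+1/10}$, which proves \eqref{moment}.

The function $G$ has Lipschitz constant $O(\Lambda)$. If $|G|\ge\frac12\Lambda^{-\kappa}$ at a point, then $|G|\ge\frac14\Lambda^{-\kappa}$ on a ball of radius $c\Lambda^{-1-\kappa}$ around it. By \eqref{moment}, the set of such points in $[-\frac12,\frac12]^{d+1}$ is covered by
\[
O\big(\Lambda^{6/5+\kappa(p_0+d+1)}\big)
\]
balls of radius $1/((d+1)\Lambda)$. Translating $\mathbf c$ only changes $\alpha$. So the same count holds in each of the $O(\Lambda^{\kappa(d+1)})$ unit cubes that we need. The total is at most $\Lambda^2$ if $\kappa$ is small and $\Lambda$ is large. \hfill$\Box$

\subsection{Proof of the crucial Lemma \ref{lemmean}}

We adapt the classical induction for Vinogradov's mean value theorem, using the broad--narrow dichotomy of \cite{BG}. At each step we spend $u$ pairs of separated variables, and confine all the others to a much smaller square.

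Let $\xi$ be the centred Gaussian vector in $\R^\Gamma$ for which
\[
\mathbb E\,e^{i\langle\xi,\Psi\rangle}=\exp(-\|\Psi\|^2/\gamma^2),\qquad\langle\xi,\Psi\rangle=\sum_{t\in\Gamma}\xi_t\Psi(t).
\]
For a square $S\subset S_0$ with $\ell(S)\ge r_0$, put
\[
\mu_S=\ell(S)^{-\beta}|\nu|\big|_S,\qquad f_S(\xi)=\int e^{i\langle\xi,\varphi_z\rangle}\,d\mu_S(z).
\]
Then $|f_S|\le1$, and $f_S$ is the average of $f_{S'}$ over the subsquares $S'$ of any given side. For $0\le i\le u$ let
\[
\ell_i=r_1\sigma^{10i},\qquad K_i=(3u-i)u,\qquad M_i=\max_{\ell(S)=\ell_i}\mathbb E|f_S|^{2K_i}.
\]
We will prove that
\begin{equation}\label{rec}
M_i\le\sigma^{u^2}M_{i+1}+\sigma^{2u^3},\qquad0\le i<u .
\end{equation}
Since $M_u\le1$, this gives $M_0\le2\sigma^{u^3}$. The lemma then follows from
\[
\int\exp\big(-\|\Psi_\bz-\Psi_0\|^2/\gamma^2\big)\,d\bm(\bz)=\mathbb E\big[e^{-i\langle\xi,\Psi_0\rangle}|f_{S_0}|^{2K}\big]\le M_0 .
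\]

\subsubsection{The dichotomy}

Fix $S$ of side $\ell=\ell_i$, so that $\sigma^{20u}\le\ell\le\sigma^{10u}$. Divide $S$ into squares $S'$ of side $\sigma\ell$. For a given $\xi$, let $F=\max|f_{S'}|$, attained at $S_*$. Call $S'$ significant if $|f_{S'}|\ge\sigma F$.

If fewer than $9(u+1)$ squares are significant, then $|f_S|\le20u\sigma F\le\sigma^{1/2}F$. Otherwise we can select significant squares $S_1,\dots,S_u$ such that $S_*,S_1,\dots,S_u$ have mutual distances at least $\sigma\ell$. In that case we use $|f_S|\le F$. Since $K_i=K_{i+1}+u\ge2u^2$, in all cases
\begin{equation}\label{bn}
|f_S|^{2K_i}\le\sigma^{2u^2}\sum_{S'}|f_{S'}|^{2K_{i+1}}+\sigma^{-2u}\sum|f_{S_*}|^{2K_{i+1}}\prod_{j=1}^u|f_{S_j}|^2 .
\end{equation}
The last sum runs over all separated tuples $(S_*,S_1,\dots,S_u)$. There are at most $\sigma^{-2u-2}$ of them.

By Jensen's inequality, we may replace $|f_{S'}|^{2K_{i+1}}$ and $|f_{S_*}|^{2K_{i+1}}$ by averages over subsquares of side $\ell_{i+1}$. So the first term in \eqref{bn} has expectation at most $\sigma^{2u^2-2}M_{i+1}$. For the second term, we show that for every $S''\subset S_*$ of side $\ell_{i+1}$,
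\begin{equation}\label{broad}
\mathbb E\Big[|f_{S''}|^{2K_{i+1}}\prod_{j=1}^u|f_{S_j}|^2\Big]\le\sigma^{3u^2}M_{i+1}+\exp(-\sigma^{-2u}).
\end{equation}
As $\exp(-\sigma^{-2u})\le\sigma^{3u^3}$, these two bounds imply \eqref{rec}.

\subsubsection{The separated variables}

The left side of \eqref{broad} is the integral of $\exp(-\|\Psi'+\Psi''\|^2/\gamma^2)$. Here
\[
\Psi'=\sum_{j=1}^u(\varphi_{z_j}-\varphi_{z_j'}),
\]
where $z_j$ and $z_j'$ are integrated against $\mu_{S_j}$. The function $\Psi''$ is a similar sum of $2K_{i+1}$ terms, whose variables are integrated against $\mu_{S''}$. We claim that $\|\Psi'+\Psi''\|\le\gamma\sigma^{-u}$ implies
\begin{equation}\label{close}
|z_j-z_j'|\le\sigma^{3u+2}\ell\quad\text{for all }1\le j\le u .
\end{equation}

Apply Lemma \ref{lemexp} with $z_0$ the centre of $S''$, with $m=3u$ and $r=2\ell$, and with the nodes $\Gamma$. By \eqref{absorb} we can take $\Delta=\sigma^u$. The sums $C_k$ belonging to $\Psi'+\Psi''$ therefore satisfy
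\[
|C_k|\le\sigma^{-2u}\big(\gamma\sigma^{-u}+(2\ell)^{3u+1}\big),\qquad u\le k\le3u .
\]
Divide by $\gamma_k\ell^k$, and put $w_j=(z_j-z_0)/\ell$ and $w'_j=(z'_j-z_0)/\ell$. By Lemma \ref{lemexp}(a), the terms of $\Psi'$ contribute $\sum_j(w_j^k-w_j'^k)+O(uC^u\ell)$. The variables of $\Psi''$ lie within $\sigma^{10}\ell$ of $z_0$, so its terms contribute $O(KC^u\sigma^{10u})$. Using \eqref{absorb} again, we obtain
\begin{equation}\label{powers}
\Big|\sum_{j=1}^u(w_j^k-w_j'^k)\Big|\le\sigma^{-3u}\big(\gamma\sigma^{-u}\ell^{-3u}+\ell+\sigma^{10u}\big)\le3\sigma^{7u}
\end{equation}
for $u\le k\le3u$.

Fix $j$ and consider the polynomial
\[
P(w)=w^u(w-w'_j)\prod_{j'\ne j}(w-w_{j'})(w-w'_{j'}).
\]
It involves only the powers $w^k$ with $u\le k\le3u$, and its coefficients are at most $C^u$. It vanishes at all of our points except possibly $w_j$. So \eqref{powers} gives $|P(w_j)|\le\sigma^{6u}$. On the other hand, the separation of the squares gives $|P(w_j)|\ge\sigma^{3u-2}|w_j-w'_j|$. This proves \eqref{close}.

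The radius in \eqref{close} is a dyadic number larger than $r_0$. A disc of this radius meets at most nine squares of the same side. Its $\mu_{S_j}$-measure is thus at most $9\sigma^{(3u+1)\beta}\le\sigma^{3u}$. Hence the tuples $(z_j,z_j')_{j\le u}$ that satisfy \eqref{close} have measure at most $\sigma^{3u^2}$. For each of them, the integral over the variables of $\Psi''$ equals
\[
\mathbb E\big[e^{i\langle\xi,\Psi'\rangle}|f_{S''}|^{2K_{i+1}}\big]\le M_{i+1}.
\]
For all other tuples the integrand is at most $\exp(-\sigma^{-2u})$. This proves \eqref{broad}, and completes the proofs of Lemma \ref{lemmean} and Theorem \ref{thmS}. \hfill$\Box$

\section{Proof of Theorem \ref{thmL1}}\label{sec4}

Let $1\le R\le N$ and $L=\lceil C\log N\rceil$, with $C$ large. The terms of level greater than $L$ in \eqref{decB} have $k\ge0$. By \eqref{tail}, their sum is $O(\|f\|_1)$. Hence
\begin{equation}\label{final}
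\sup_{R\le N}|B_Rf|\lesssim Mf+\|f\|_1+\cO_Lf ,
\end{equation}
and \eqref{eqL1} follows from Proposition \ref{propO}.

Now take $N_j=2^{2^j}$. For every $\delta>0$ and $j\ge2$, \eqref{eqL1} gives
\[
\Big|\Big\{\sup_{R\le N_j}|B_Rf|>\delta\,2^{j/2}j^2\Big\}\Big|\lesssim\delta^{-1}j^{-3/2}\|f\|_1 .
\]
The right side is summable in $j$. For $N_{j-1}<R\le N_j$ we have $2^{j/2}j^2\sim(\log R)^{1/2}(\log\log R)^2$. The second assertion follows from the Borel--Cantelli lemma, applied along a sequence $\delta\to0$. \hfill$\Box$

\end{document}
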